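\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\Ran}{\mathbb R_{\mathrm{an}}}
\newcommand{\Rae}{\mathbb R_{\mathrm{an},\exp}}
\newcommand{\ext}{{\textstyle\bigwedge}^2}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Hom}{Hom}
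\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\acl}{acl}

\title{Uncountably categorical structures in o-minimal theories\\ and the dilogarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, beyond Morley rank one, categoricity and o-minimality together do not force a structure to come from complex geometry, even when it contains the complex field.
\smallskip

\noindent{\bf Theorem.} There is an uncountably categorical structure $\CB$ of Morley rank $3$, in a finite language, which interprets $\C$ and is definable in $\Rae$, but is interpretable neither in an algebraically closed field, nor in a real closed field, nor in compact complex manifolds. Its definable sets are holomorphic for a unique almost complex structure, and this structure is nowhere integrable.
\smallskip

\noindent The obstruction is the Borel regulator on the Bloch group. One sentence true in $\CB$ characterizes the Bloch--Wigner dilogarithm, up to a scalar, in every o-minimal expansion of the real field.
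\end{abstract}

\section{Introduction}

\subsection{Zilber's Conjecture beyond rank one}

Zilber's Trichotomy Conjecture is usually stated for strongly minimal sets, but it was proposed in \cite{Zi} as part of a classification of uncountably categorical structures. The expectation was that such a structure, unless its geometry is degenerate or linear, interprets an algebraically closed field and is in turn described by the algebraic geometry of that field.

Hrushovski's construction \cite{Hr} showed that some further hypothesis is needed, and the successful hypotheses have been topological. Two amendments to the expected picture appeared along the way. Compact complex manifolds have finite Morley rank and need not be algebraic \cite{Zi2}. Also, there are Zariski geometries which are finite covers of algebraic curves and cannot be interpreted in an algebraically closed field \cite{HZ}; see \cite{SSZ} for a related example. In both cases the structure is still complex analytic up to a finite cover.

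\subsection{The connection to o-minimality}

The starting point of this paper is the following theorem of Eleftheriou, Hasson and Peterzil, which extends work of Hasson and Kowalski \cite{HK}.

\begin{theorem}[\cite{EHP}]\label{ehp}
A non-locally modular strongly minimal expansion of a $2$-dimensional group, definable in an o-minimal expansion of a real closed field, is a one-dimensional algebraic group over an algebraically closed field $K$, with its full algebraic structure. It is bi-interpretable with $K$.
\end{theorem}

In the course of that proof, strong minimality is shown to imply the Cauchy--Riemann equations for a certain almost complex structure, whose integrability then follows from the theorem itself. In view of Zilber's original programme, it is natural to ask whether the same mechanism operates in all ranks.
\medskip

\noindent{\bf The o-minimal algebraicity question.} {\em Let $\CN$ be an uncountably categorical structure which is definable in an o-minimal expansion of the real field and interprets an infinite field. Is $\CN$, up to a finite cover, interpretable in the complex field, or at least in compact complex manifolds?}

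\begin{remark}
The known results point to a positive answer.
\begin{enumerate}
\item By Peterzil and Starchenko \cite{PS}, the structure induced on the field is pure. So the answer is positive whenever $\CN$ is internal to the field.
\item By \cite{HOP} and Castle \cite{Ca}, a non-locally modular strongly minimal structure definable in an o-minimal field has o-minimal dimension $2$, as a complex curve does.
\item There are uncountably categorical covers of $\C$ whose fibres are affine lines and which are not internal to $\C$; see \cite{HPP}, and \cite{Hr2} for the general theory of covers. The examples of \cite{HPP} are reducts of algebraic varieties.
\end{enumerate}
\end{remark}

We answer the question negatively. Let
\[D(z)=\operatorname{Im}\Li_2(z)+\arg(1-z)\log|z|\]
be the Bloch--Wigner dilogarithm. For $c\in\C$, let $\CB_c$ be the structure with two sorts, the field $\C$ and the set $P=\C^\times\times\C^\times\times\C$, and with the following operations:
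\begin{equation}\label{ops}
\begin{gathered}
\pi(x,y,u)=(x,y),\qquad (x,y,u)+a=(x,y,u+a),\qquad \iota(x,y,u)=(y,x,-u),\\
(x,y,u)\oplus(x',y,u')=(xx',y,u+u'),\qquad S(x)=(x,1-x,cD(x)).
\end{gathered}
\end{equation}
The coordinate $u$ is not part of the language. Put $\CB=\CB_1$. We write CCM for the theory of compact complex manifolds with their analytic subsets. Our main result is the following.

\begin{theorem}\label{main}
The structure $\CB$ is definable in $\Rae$, and there is a sentence $\varphi$, true in $\CB$, such that the following hold.
\begin{enumerate}
\item $\CB$ is uncountably categorical, $P$ has Morley rank $3$, and the definable subsets of $\C^n$ are the constructible ones.
\item No model of $\varphi$ is interpretable in a model of $\mathrm{ACF}_0$, $\mathrm{RCF}$, $\Th(\Ran)$ or $\mathrm{CCM}$. No model of $\Th(\CB)$ is interpretable in an algebraically closed field.
\item If $E$ is a definable equivalence relation on $P$ with finite classes, then $P/E$, with its induced structure, interprets $\CB$. Thus {\rm (2)} cannot be repaired by a finite cover or quotient.
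\item Every model of $\varphi$ interpretable in an o-minimal expansion of the real field is Borel isomorphic to $\CB_c$ for some $c\neq0$.
\item Every real algebraic number is $\emptyset$-definable in $\CB$.
\item There is a unique almost complex structure $J$ on $P$ for which the operations \eqref{ops} are holomorphic. Every definable subset of $P^n$ is a finite union of holomorphic images of connected almost complex manifolds. The structure $J$ is nowhere integrable.
\end{enumerate}
\end{theorem}

So in higher rank the Cauchy--Riemann equations can hold while integrability fails, and a stable theory can require a transcendental o-minimal structure for its realization. The theorem concerns the algebraicity half of Zilber's picture. It does not bear on the existence of a field in rank one, and $\CB$ is not an expansion of a group.

\subsection{The general strategy: from regulators to stable theories}

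Any model of the obvious axioms for \eqref{ops} can be given coordinates in which $S(x)=(x,1-x,f(x))$. The function $f$ is not determined by the model. What is determined are the sums $\sum n_if(x_i)$ for which $\sum n_i\,x_i\wedge(1-x_i)=0$. We call these the \emph{holonomy} of the model, and we show in Section \ref{sec-covers} that they are definable and form a complete invariant.

For most functions $f$ the holonomy would define a non-algebraic function on the field and destroy stability. For $f=D$ it is constant in algebraic families. In Section \ref{sec-cat} we deduce that the dilogarithm contributes only countably many constants to the field, whence categoricity. These constants are the values of the Borel regulator.

In Section \ref{sec-omin} we show that in an o-minimal model the coordinates can be chosen Borel, and in $\Ran$ even definable. Bloch's uniqueness theorem then identifies $f$ with a multiple of $D$. Section \ref{sec-J} treats the almost complex structure, and Section \ref{sec-last} collects the results.

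The geometric ingredients are classical. The set $P$ is a biextension in the sense of Mumford \cite{Mu}. The idea that the dilogarithm trivializes a bimultiplicative torsor along the curve $x+y=1$, and the rigidity of the regulator, go back to Bloch \cite{Bl} and Deligne \cite{De}. Our contribution is to show that forgetting the coordinate $u$ produces a categorical theory, and that this theory still determines $D$.

\section{Preliminaries}

We use \cite{Ma} for stability and \cite{vdD} for o-minimality. Definable means definable with parameters. Recall that in an o-minimal expansion of a field interpretable structures are definable, and that definable choice holds. An infinite field definable in an o-minimal expansion of $\R$ is definably isomorphic to $\R$ or $\C$ \cite[Theorem 4.1]{PSt}.

\subsection{The dilogarithm}

For a field $K$, write $K^\times_\Q=K^\times\otimes\Q$ and let
\[\delta:\Q[K\setminus\{0,1\}]\to\ext K^\times_\Q,\qquad [x]\mapsto x\wedge(1-x).\]
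Put $\CA(K)=\ker\delta$. This space contains the elements
\begin{equation}\label{five}
\begin{gathered}
{[x]}+[1-x],\qquad [x]+[1/x],\\
[x]-[y]+\Big[\frac yx\Big]-\Big[\frac{1-x^{-1}}{1-y^{-1}}\Big]+\Big[\frac{1-x}{1-y}\Big]\quad(x\ne y),
\end{gathered}
\end{equation}
and its quotient by their span is the Bloch group of $K$, tensored with $\Q$. If $\omega^2-\omega+1=0$, then $1-\omega=\omega^{-1}$, so $[\omega]\in\CA(K)$. We extend functions on $K\setminus\{0,1\}$ linearly to formal sums.

The following properties of $D$ can be found in \cite{Za}. It is real analytic on $\C\setminus\{0,1\}$, it vanishes on the elements \eqref{five}, it satisfies $D(\bar z)=-D(z)$, and $D(\omega)\neq0$. Moreover
\begin{equation}\label{dD}
dD=\eta(z,1-z),\qquad\text{where }\ \eta(x,y)=\log|x|\,d\arg y-\log|y|\,d\arg x .
\end{equation}

\begin{fact}[{Bloch \cite[Theorem 7.4.4]{Bl}}]\label{bloch}
A measurable function $\C\setminus\{0,1\}\to\R$ which vanishes on the elements \eqref{five} is a constant multiple of $D$.
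\end{fact}

Equality almost everywhere gives equality everywhere here: fix $x$ in the five-term relation and choose $y$ so that the other four arguments avoid the exceptional null set.

\begin{fact}[Borel \cite{Bo}, with \cite{Bl, Su}; see \cite{NY}]\label{borel}
Let $\tau_1,\dots,\tau_r$ be distinct, pairwise non-conjugate, non-real embeddings of a number field $F$ into $\C$. Then the functions $\beta\mapsto D(\tau_j\beta)$ on $\CA(F)$ are linearly independent over $\R$.
\end{fact}

\begin{lemma}\label{Ddef}
The function $D$ is definable in $\Rae$ and is not definable in $\Ran$.
\end{lemma}
\begin{proof}
Since $D(z)=-D(1/z)=-D(1-z)$, it suffices to define $D$ on $\{|z|\le1,\ \operatorname{Re}z\le1/2\}$. Both $\Li_2(z)$ and $\arg(1-z)$ are analytic near this compact set, which gives the first claim. As $s\to0^+$ we have $D(is)/s=\log(1/s)+O(1)$. An unbounded germ definable in $\Ran$ grows at least like a power, which gives the second.
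\end{proof}

\subsection{Primitives in $\Ran$}

We use the preparation theorem of Lion and Rolin \cite{LR}, in the form given in \cite[\S2]{CM}.

\begin{fact}\label{prep}
Let $g(y,z)$ be a real function definable in $\Ran$, where $z$ is a single variable. Its domain has a finite partition into definable sets $A$, compatible with any given finite family of definable sets, such that the non-empty fibres $A_y$ are either all points or all open intervals, and in the second case
\[g(y,z)=a(y)|z-\xi(y)|^r\,U\big(v(y),\ b(y)|z-\xi(y)|^{1/p},\ c(y)|z-\xi(y)|^{-1/p}\big)\]
on $A$. Here $r\in\Q$, $p$ is a positive integer, the maps $a,b,c,\xi,v$ are definable, $\xi(y)\notin A_y$, and $\xi=0$ if the fibres are unbounded. The argument of $U$ is bounded on $A$, and $U$ is analytic near the closure of its range. Finitely many functions can be prepared on the same partition.
\end{fact}

\begin{lemma}\label{primitive}
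Let $g:Y\times\R\to\C$, and a family $(F_y)_{y\in Y}$ of finite subsets of $\R$, be definable in $\Ran$.
\begin{enumerate}
\item There are definable $\kappa(y)$, $G(y,z)$ and intervals $I_y=(z_y,\infty)$, disjoint from $F_y$, such that $\partial G/\partial z=g-\kappa(y)/z$ on $I_y$.
\item There are $\varepsilon>0$, a definable $G(y,z)$ and a definable family of intervals $I_y\subseteq(0,1)\setminus F_y$ of length $\varepsilon$, such that $\partial G/\partial z=g$ on $I_y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Prepare the real and imaginary parts of $g$ simultaneously, compatibly with the $F_y$. We treat one of the parts.

(1) On a piece whose fibres are unbounded above, $\xi=0$, and $b=0$ by boundedness. Omit the corresponding variable of $U$. Let $W$ be the closure of the range of $v$. Since $U$ is analytic near the compact set $W\times\{0\}$, there is $\rho>0$ such that $U(v,w)=\sum_jU_j(v)w^j$ converges for $|w|\le2\rho$, uniformly for $v$ in a complex neighbourhood of $W$. So for large $z$,
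\[g=\sum_j a(y)U_j(v(y))\,c(y)^jz^{r-j/p}.\]
Finitely many terms have exponent greater than $-1$, and these have definable primitives. The term of exponent $-1$, if any, is $\kappa(y)/z$. The remaining terms integrate to $a(y)z^{r+1}\widetilde U(v(y),c(y)z^{-1/p})$, where $\widetilde U$ is analytic near $W\times[-\rho,\rho]$. This is definable.

(2) Suppose that $Y\times(0,1)$ is partitioned into $M$ pieces, and put $\varepsilon=1/(3M)$. For each $y$ choose definably an interval of length $3\varepsilon$ inside one fibre $A_y$, and let $I_y=(z_0,z_0+\varepsilon)$ be its middle third. Write $z=z_0+s$ and $\lambda=1/(z_0-\xi)$. Then $|\lambda|\le1/\varepsilon$, and $z-\xi=(z_0-\xi)(1+\lambda s)$ with $1/2\le1+\lambda s\le2$. Substituting, we get $g=a_1(y)F(w(y),s)$, where $a_1$ and $w$ are definable, the range of $w$ has compact closure $W$, and $F$ is analytic near $W\times[0,\varepsilon]$. The function $\int_0^sF(w,s')\,ds'$ is analytic near the same compact set, so its restriction is definable.
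\end{proof}

\section{Steinberg covers}\label{sec-covers}

\subsection{The axioms}

Let $L$ be the language of $\CB$. We write $P_{x,y}=\pi^{-1}(x,y)$ and $P_{\bullet,y}=\bigcup_xP_{x,y}$.

\begin{definition}\label{axioms}
A \emph{Steinberg cover} is an $L$-structure $\CN=\langle K,P;\dots\rangle$ such that:
\begin{enumerate}
\item $K$ is an algebraically closed field of characteristic zero.
\item $\pi:P\to K^\times\times K^\times$ is surjective, and $(K,+)$ acts simply transitively on each fibre.
\item Each $\langle P_{\bullet,y},\oplus\rangle$ is a commutative group, the first coordinate of $\pi$ is a homomorphism on it, and $(p+a)\oplus q=(p\oplus q)+a$.
\item $\iota$ is an involution which sends $P_{x,y}$ to $P_{y,x}$, and $\iota(p+a)=\iota(p)-a$.
\item Put $p\oplus'q=\iota(\iota p\oplus\iota q)$. Whenever both sides are defined,
\[(p\oplus q)\oplus'(p'\oplus q')=(p\oplus'p')\oplus(q\oplus'q').\]
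\item $S(x)\in P_{x,1-x}$ for all $x\in K\setminus\{0,1\}$.
\end{enumerate}
\end{definition}

For $p,q$ in the same fibre, $p-q$ denotes the element $a\in K$ with $p=q+a$. Given any function $f:K\setminus\{0,1\}\to K$, the formulas \eqref{ops}, with $f$ in place of $cD$, define a Steinberg cover $\CP(K,f)$.

\subsection{Splittings}

A section $t$ of $\pi$ is \emph{bi-additive} if
\[t(xx',y)=t(x,y)\oplus t(x',y)\quad\text{and}\quad t(x,yy')=t(x,y)\oplus't(x,y').\]
It is a \emph{splitting} if in addition $\iota t(x,y)=t(y,x)$. Given a splitting $t$, put
\[f_t(x)=S(x)-t(x,1-x).\]
Then $(x,y,u)\mapsto t(x,y)+u$ is an isomorphism from $\CP(K,f_t)$ onto $\CN$.

\begin{lemma}\label{split}
Let $\CN$ be a Steinberg cover.
\begin{enumerate}
\item If $t_0$ is a bi-additive section and $t_1(x,y)=\iota t_0(y,x)$, then $t_0+\frac12(t_1-t_0)$ is a splitting.
\item $\CN$ has a splitting.
\item If $t$ is a splitting, then the splittings are exactly the maps $t(x,y)+b(x\wedge y)$, with $b:\ext K^\times_\Q\to K$ linear.
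\end{enumerate}
\end{lemma}
\begin{proof}
(1) The involution $\iota$ exchanges $\oplus$ and $\oplus'$, so $t_1$ is bi-additive and $b=t_1-t_0$ is a bihomomorphism into $K$. Applying $\iota$ to $t_1=t_0+b$ shows that $b$ is symmetric. Hence $t=t_0+b/2$ is bi-additive, and $\iota t(x,y)=t_1(y,x)-b(x,y)/2=t(y,x)$.

(2) Let $H_y$ be the set of homomorphic sections of $P_{\bullet,y}\to K^\times$. The kernel of this map is $(K,+)$, which is divisible. So $H_y$ is non-empty, and it is a torsor under $V=\Hom(K^\times,K)$. By axiom (5), the pointwise operation $\oplus'$ maps $H_y\times H_{y'}$ to $H_{yy'}$. It is associative, commutative and compatible with the action of $V$, so it makes $\bigsqcup_yH_y$ a commutative group, an extension of $K^\times$ by $V$. As $V$ is divisible, this extension splits. A splitting of it is a bi-additive section of $\pi$, and we apply (1).

(3) Two splittings differ by an antisymmetric bihomomorphism into the $\Q$-vector space $K$, and conversely.
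\end{proof}

\subsection{Holonomy}

By Lemma \ref{split}(3), replacing $t$ by another splitting changes $f_t$ by $-b\circ\delta$. So the following does not depend on $t$.

\begin{definition}
The \emph{holonomy} of $\CN$ is the restriction $h:\CA(K)\to K$ of $f_t$.
\end{definition}

\begin{proposition}\label{iso}
Let $\CN,\CN'$ be Steinberg covers. A field isomorphism $\sigma:K\to K'$ extends to an isomorphism $\CN\to\CN'$ if and only if $h'(\sigma\beta)=\sigma(h(\beta))$ for all $\beta\in\CA(K)$.
\end{proposition}
\begin{proof}
Necessity is clear. For the converse we may assume that $K=K'$ and $\sigma$ is the identity. Choose splittings $t,t'$. The linear map $f_t-f_{t'}$ vanishes on $\ker\delta$, so it equals $b\circ\delta$ for some linear $b:\ext K^\times_\Q\to K$. Then $f_{t+b}=f_{t'}$, and both structures are isomorphic over $K$ to $\CP(K,f_{t'})$.
\end{proof}

To see that the holonomy is definable, we record the multiplicative relations which make a sum of wedges vanish. A \emph{pattern} is a pair $(n,\Lambda)$, where $n\in\Z^k$ and $\Lambda\le\Z^{2k}$ is a subgroup such that
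\[\sum_{i=1}^k n_i\,e_i\wedge e_{k+i}\in\Lambda_\Q\wedge\Q^{2k}.\]
Here $e_1,\dots,e_{2k}$ is the standard basis. Let $Y_\Lambda$ be the set of $z=(x_1,\dots,x_k,y_1,\dots,y_k)$ in $(K^\times)^{2k}$ with $z^m=1$ for all $m\in\Lambda$. On $Y_\Lambda$ we have $\sum n_i\,x_i\wedge y_i=0$.

Conversely, suppose that $\sum n_i\,x_i\wedge y_i=0$, and let $\Lambda$ be the group of all multiplicative relations of $z$. Then $\ext(\Q^{2k}/\Lambda_\Q)$ embeds in $\ext K^\times_\Q$, so $(n,\Lambda)$ is a pattern.

\begin{lemma}\label{definable}
For each pattern $(n,\Lambda)$ there is an $L$-formula without parameters which defines, in every Steinberg cover and for every splitting $t$, the function
\[(p_1,\dots,p_k)\mapsto\sum_in_i\big(p_i-t(\pi p_i)\big)\]
on the set of tuples lying over $Y_\Lambda$.
\end{lemma}
\begin{proof}
Add a function symbol $t$ to $L$, together with the axioms saying that $t$ is a splitting. By Lemma \ref{split}(3), the displayed function is the same for any two expansions of a given Steinberg cover. By compactness and Craig interpolation, its graph is equivalent, modulo the expanded theory, to an $L$-formula. Every Steinberg cover has such an expansion.
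\end{proof}

Taking $p_i=S(x_i)$, we see that $h(\sum n_i[x_i])$ is a definable function on the variety
\[X_\Lambda=\{x\in(K\setminus\{0,1\})^k:(x_1,\dots,x_k,1-x_1,\dots,1-x_k)\in Y_\Lambda\}.\]

\begin{definition}\label{phi}
Let $\varphi$ be the conjunction of axioms (2)--(6) of Definition \ref{axioms} with the following statements, the last two expressed by means of Lemma \ref{definable}:
\begin{enumerate}
\item[(a)] $K$ is a field in which $2\ne0$ and every element is a square;
\item[(b)] $h$ vanishes on the elements \eqref{five};
\item[(c)] $h([\omega])\neq0$ for some root $\omega$ of $X^2-X+1$.
\end{enumerate}
\end{definition}

Each of the three families in \eqref{five} comes from a single pattern, so $\varphi$ is one sentence. The holonomy of $\CB_c$ is $cD$, and hence $\CB_c\models\varphi$ for every $c\ne0$.

\section{Uncountable categoricity}\label{sec-cat}

In this section $T=\Th(\CB)$. Let $K_0\subseteq\C$ be the algebraic closure of the field generated by the numbers $D(\beta)$, $\beta\in\CA(\Qb)$. It is countable, and $K_0\subseteq\acl(\emptyset)$ by Lemma \ref{definable}.

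\subsection{Rigidity of the holonomy}

\begin{lemma}\label{rigid}
For every pattern $(n,\Lambda)$, the function $\sum n_iD(x_i)$ is constant on each irreducible component of $X_\Lambda(\C)$, and its value there lies in $K_0$.
\end{lemma}
\begin{proof}
The form $\eta$ in \eqref{dD} is additive in each argument and antisymmetric. By the definition of a pattern, $\sum n_i\eta(x_i,1-x_i)$ is a rational combination of forms $\eta(z^m,z_j)$ with $m\in\Lambda$. These vanish on $X_\Lambda$, since $z^m=1$ there. So the function is constant on the smooth locus of each component, which is connected and dense, and by continuity on the whole component. The component is defined over $\Qb$ and therefore has a $\Qb$-point.
\end{proof}

\begin{theorem}\label{categorical}
The theory $T$ is uncountably categorical. In each of its models the definable subsets of $K^n$ are constructible, and $P$ has Morley rank $3$.
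\end{theorem}
\begin{proof}
As $K_0\subseteq\acl(\emptyset)$, every model of $T$ expands to a model of the theory $T(K_0)$ of $\CB$ with constants for $K_0$. By Lemmas \ref{definable} and \ref{rigid}, for each pattern and each irreducible component of $X_\Lambda$, this theory says that the holonomy takes a specified value in $K_0$ on that component.

Every element of $\CA(K)$ has a non-zero integer multiple which comes from a pattern. Hence, for any two models of $T(K_0)$, every isomorphism of their fields over $K_0$ preserves the holonomy. By Proposition \ref{iso} it extends to an isomorphism of the models. If the models have the same uncountable cardinality, then their fields have that transcendence degree over $K_0$, so such an isomorphism exists. Thus $T$ is uncountably categorical.

The same argument shows that every automorphism of $K$ over $K_0$ extends to the model. So the $\emptyset$-definable subsets of $K^n$ are constructible. Since $T$ is stable, $K$ is stably embedded, and the same holds with parameters. Finally, $P$ is fibred over $K^\times\times K^\times$ with fibres in definable bijection with $K$, and Morley rank is additive in uncountably categorical theories.
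\end{proof}

In particular $D$ is not definable in $\CB$, and neither is the coordinate $u$.

\begin{remark}\label{aut}
The automorphisms of a Steinberg cover over $K$ are the maps $p\mapsto p+b(x\wedge y)$, for $p\in P_{x,y}$, where $b$ is linear and vanishes on the image of $\delta$. By Matsumoto's presentation of $K_2$, they form the group $\Hom(K_2(K),K)$.
\end{remark}

\subsection{Two corollaries}

Although $L$ is finite and the field is pure, the theory names many constants.

\begin{corollary}\label{real}
Every real algebraic number is $\emptyset$-definable in $\CB$.
\end{corollary}
\begin{proof}
Let $\sigma$ be an automorphism of an elementary extension of $\CB$, and let $g$ be its restriction to $\Qb$. It suffices to show that $g$ fixes $\Qb\cap\R$ pointwise. Write $\gamma$ for complex conjugation, and let $F$ be a finite Galois extension of $\Q$ containing $i$.

For $\beta\in\CA(F)$ we have $h(\beta+\gamma\beta)=0$. Applying $\sigma$ gives
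\[D(g\beta)+D(g\gamma\beta)=0.\]
The embeddings $g$ and $g\gamma$ of $F$ are distinct and non-real, so by Fact \ref{borel} they are conjugate. That is, $g\gamma=\gamma g$ on $F$. As $F$ was arbitrary, $g$ preserves the field $\Qb\cap\R$, which has no non-trivial automorphisms.
\end{proof}

By \cite{NY}, the volume of an orientable hyperbolic $3$-manifold of finite volume is $D(\beta)$ for some $\beta\in\CA(\Qb)$. So all these volumes lie in $\acl(\emptyset)$ as well.

\begin{corollary}\label{quotient}
Let $\CN\models T$, and let $E$ be a definable equivalence relation on $P$ with finite classes. Then $P/E$, with the structure induced over the parameters of $E$, interprets $\CN$.
\end{corollary}
\begin{proof}
It suffices to present $K$ and $P$ as definable images of definable subsets of powers of $P/E$. The classes have bounded size, since $T$ eliminates $\exists^\infty$. To a class $C$ attach the polynomial $\prod_{p\in C}(X-x(p))$, where $x(p)$ is the first coordinate of $\pi(p)$. Infinitely many polynomials arise, so one of the coefficients defines a map $P/E\to K$ with cofinite image. Every element of $K$ is a difference of two of its values.

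If $C$ meets $P_{x,y}$, let $m(C,x,y)$ be the barycentre of the finite set $C\cap P_{x,y}$ in the affine line $P_{x,y}$. The map $(C,x,y,a)\mapsto m(C,x,y)+a$ sends a definable subset of $(P/E)\times K^3$ onto $P$.
\end{proof}

\section{Covers definable in o-minimal structures}\label{sec-omin}

Throughout this section, $\CM$ is an o-minimal expansion of the real field and $\CN$ is a Steinberg cover, definable in $\CM$, whose field is $\C$. Definability now refers to $\CM$. No continuity is assumed of the operations of $\CN$.

Choose a definable section of $\pi$. It identifies $P_{\bullet,y}$ with $\C^\times\times\C$, with the group law
\[(x,u)\oplus(x',u')=(xx',u+u'+\alpha_y(x,x')).\]
The function $\alpha$ is definable, and associativity gives
\begin{equation}\label{cocycle}
\alpha_y(x,x')+\alpha_y(xx',z)=\alpha_y(x,x'z)+\alpha_y(x',z).
\end{equation}

\subsection{Splitting in one variable}

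\begin{lemma}\label{sections}
There are homomorphic sections $s_y:\C^\times\to P_{\bullet,y}$ such that $(x,y)\mapsto s_y(x)$ is Borel. If $\CM=\Ran$, this map can be chosen definable.
\end{lemma}
\begin{proof}
Since $\C^\times=\R_{>0}\times S^1$, it suffices to construct sections over each factor $H$. Let $\partial$ be the invariant derivation of $H$, namely $z\,d/dz$ on $\R_{>0}$ and $d/d\theta$ on $S^1$. All choices below are made definably in $y$, which we drop from the notation.

Let $V$ be the set of $z\in H$ such that $\alpha|_{H^2}$ is $C^1$ near $(z,w)$ for all but finitely many $w\in H$. By cell decomposition, $V$ is cofinite in $H$.
\medskip

\noindent{\bf Claim 1.} {\em There is a definable $g:V\to\C$ such that, whenever $z,xz\in V$, the derivative $\partial_z\alpha(x,z)$ exists and equals $g(xz)-g(z)$.}

\begin{proof}[Proof of Claim 1]
By \eqref{cocycle},
\[\alpha(x,z)=\alpha(x,zw)+\alpha(z,w)-\alpha(xz,w).\]
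Fix $x$ and $z$ with $z,xz\in V$. For all but finitely many $w$, each term on the right is differentiable in $z$ at this point. So $k(x,z)=\partial_z\alpha(x,z)$ exists. Differentiating \eqref{cocycle} gives
\[k(xx',z)=k(x,x'z)+k(x',z)\qquad\text{for }z,\,x'z,\,xx'z\in V.\]
Fix $z_0\in V$ and put $g(z)=k(z/z_0,z_0)$. The last identity, at $z_0$ and with $x'=z/z_0$, reads $g(xz)=k(x,z)+g(z)$.
\end{proof}

We next choose an interval $I\subseteq V$, a constant $\kappa$, and a function $G$ on $I$ with $\partial G=g-\kappa$. For $H=\R_{>0}$ we require $I$ to be unbounded above. For $H=S^1$ we require it to be an arc whose length $\varepsilon<\pi$ is independent of $y$.

In general, choose such an $I$ on which $g$ is continuous, which is possible by uniform finiteness. Put $\kappa=0$, and let $G$ be the integral of $g$ from a chosen point of $I$. Then $G$ is Borel in $(y,z)$. If $\CM=\Ran$, use Lemma \ref{primitive} instead, applied to $g(z)/z$ or to $g(e^{i\theta})$. Then $G$ is definable in $(y,z)$.
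\medskip

\noindent{\bf Claim 2.} {\em For each $x$ with $I\cap x^{-1}I\neq\emptyset$, there is a unique $\chi(x)\in P_{x,y}$ such that}
\[\chi(x)\oplus(z,G(z))=(xz,G(xz))\qquad\text{\em for all }z\in I\cap x^{-1}I.\]
{\em If $z,x'z,xx'z\in I$ for some $z$, then $\chi(xx')=\chi(x)\oplus\chi(x')$.}

\begin{proof}[Proof of Claim 2]
By Claim 1, the function $G(xz)-G(z)-\alpha(x,z)$ of $z$ has derivative zero on the interval $I\cap x^{-1}I$. Its constant value is the second coordinate of $\chi(x)$. For the last assertion, add each side to $(z,G(z))$ and cancel.
\end{proof}

If $H=\R_{>0}$, then $\chi$ is defined everywhere and is the required section.

If $H=S^1$, fix an integer $N>4\pi/\varepsilon$. For $0\le\theta\le4\pi$ let $\Phi(\theta)$ be the $N$-fold $\oplus$-sum of $\chi(e^{i\theta/N})$. It lies over $e^{i\theta}$. By Claim 2,
\[\Phi(\theta+\theta')=\Phi(\theta)\oplus\Phi(\theta')\qquad(0\le\theta,\theta'\le2\pi).\]
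Put $m=\Phi(2\pi)-\Phi(0)\in\C$. The map $\Phi(\theta)-m\theta/2\pi$ is additive in the same sense, and it sends $2\pi$ to the neutral element. So it defines a homomorphic section over $S^1$.

In both cases the section is Borel in $(x,y)$. If $\CM=\Ran$ it is definable, since $e^{i\theta}$ is definable on bounded intervals.
\end{proof}

\subsection{Recovering the dilogarithm}

\begin{proposition}\label{borelsplit}
$\CN$ has a Borel splitting. If $\CM=\Ran$, it has a definable splitting.
\end{proposition}
\begin{proof}
By Lemma \ref{split}(1) it is enough to find a Borel, respectively definable, bi-additive section. The Borel homomorphisms $\C^\times\to(\C,+)$ are the maps $a\log|x|$. Hence any two Borel homomorphic sections of $P_{\bullet,y}$ differ by such a map.

Suppose first that $\CM=\Ran$. The logarithm is not definable, so $s_y$ is the only definable homomorphic section of $P_{\bullet,y}$. By axiom (5), $s_y\oplus's_{y'}$ is a definable homomorphic section of $P_{\bullet,yy'}$. It therefore equals $s_{yy'}$, and $s_y(x)$ is bi-additive.

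In general, put $e(y)=\iota s_2(y)\in P_{2,y}$. Then $e$ is Borel and $e(yy')=e(y)\oplus'e(y')$. Let
\[t_0(x,y)=s_y(x)+\frac{e(y)-s_y(2)}{\log2}\,\log|x|.\]
For each $y$, this is the unique Borel homomorphic section of $P_{\bullet,y}$ with value $e(y)$ at $2$. The section $t_0(\cdot,y)\oplus't_0(\cdot,y')$ has value $e(yy')$ at $2$, so it equals $t_0(\cdot,yy')$.
\end{proof}

\begin{theorem}\label{rigidity}
Let $\CM$ be an o-minimal expansion of the real field, and let $\CN\models\varphi$ be interpretable in $\CM$. Then $\CN$ is Borel isomorphic to $\CB_c$ for some $c\ne0$. No such $\CN$ exists when $\CM=\Ran$.
\end{theorem}
\begin{proof}
We may assume that $\CN$ is definable. By Definition \ref{phi}(a), its field is infinite and is not real closed. So we may definably identify it with $\C$, and $\CN$ is a Steinberg cover.

Let $t$ be given by Proposition \ref{borelsplit}. The function $f_t$ is Borel, and it vanishes on the elements \eqref{five} by Definition \ref{phi}(b). Fact \ref{bloch}, applied to its real and imaginary parts, gives $f_t=cD$. By Definition \ref{phi}(c), $c\neq0$. The map $(x,y,u)\mapsto t(x,y)+u$ is the required isomorphism.

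If $\CM=\Ran$, then $t$ is definable, and hence so is $D=f_t/c$. This contradicts Lemma \ref{Ddef}.
\end{proof}

\section{The almost complex structure}\label{sec-J}

We return to $\CB$, and regard $P$ as a real manifold. An almost complex structure $J$ on $P$ is \emph{compatible} if $\pi$, the action $\C\times P\to P$, and the maps $\oplus$, $\iota$ and $S$ are holomorphic. Note that when $\pi$ is holomorphic, the domain of $\oplus$ is an almost complex submanifold of $P^2$.

\subsection{Uniqueness and non-integrability}

\begin{theorem}\label{J}
There is exactly one compatible almost complex structure $J$ on $P$. Its $(1,0)$-forms are spanned by $dx$, $dy$ and $du-\vartheta$, where
\[\vartheta(x,y)=\frac i2\Big(\log|x|\,\frac{d\bar y}{\bar y}-\log|y|\,\frac{d\bar x}{\bar x}\Big).\]
It is not integrable on any non-empty open set.
\end{theorem}
\begin{proof}
The projection and the action are holomorphic exactly when the $(1,0)$-forms are spanned by $dx$, $dy$ and $du-\vartheta$, for a form
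\[\vartheta=A(x,y)\frac{d\bar x}{\bar x}+B(x,y)\frac{d\bar y}{\bar y}\]
whose coefficients do not depend on $u$. The form $\vartheta$ is then uniquely determined by $J$.

The map $\oplus$ is holomorphic exactly when $\vartheta(xx',y)=\vartheta(x,y)+\vartheta(x',y)$, as forms in $(x,x',y)$. Comparing coefficients, this says that $A$ does not depend on $x$ and that $B$ is additive in $x$. The map $\iota$ is holomorphic exactly when $B(x,y)=-A(y,x)$. Together these conditions say that $B$ is a continuous homomorphism in $x$ alone. So $B=\lambda\log|x|$ and $A=-\lambda\log|y|$ for some $\lambda\in\C$.

Finally, $S$ is holomorphic exactly when $\bar\partial D=\vartheta(x,1-x)$. The $(0,1)$-part of $d\arg z$ is $\frac i2\,d\bar z/\bar z$, and $\bar\partial D$ is not identically zero. So by \eqref{dD} this holds if and only if $\lambda=i/2$.

For the last assertion, the $(0,2)$-part of $d(du-\vartheta)$ is
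\[-\bar\partial\vartheta=-\frac i2\,\frac{d\bar x}{\bar x}\wedge\frac{d\bar y}{\bar y},\]
which vanishes nowhere.
\end{proof}

\subsection{Definable sets are holomorphic}

\begin{proposition}\label{holomorphic}
Every subset $X\subseteq P^n$ definable in $\CB$ is a finite union of images of holomorphic maps from connected almost complex manifolds to $(P^n,J)$.
\end{proposition}
\begin{proof}
Let $\CB^*$ be a sufficiently saturated and homogeneous elementary extension of $\CB$, with field $K$. Take $p\in X(\CB^*)$, with $\pi(p_i)=(x_i,y_i)$. By compactness it suffices to find a subset of $X$, definable in $\CB$ and of the required form, whose extension to $\CB^*$ contains $p$.

Let $W\subseteq\ext K^\times_\Q$ be the sum of $\ext\C^\times_\Q$ and the image of $\delta$. Let $L_0$ be the space of $\lambda\in\Q^n$ with $\sum\lambda_i\,x_i\wedge y_i\in W$, and fix a basis of $L_0$. For each basis vector $\lambda$, write
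\begin{equation}\label{relation}
\sum_i\lambda_i\,x_i\wedge y_i=\sum_jn_j\,z_j\wedge(1-z_j)+\sum_km_k\,a_k\wedge b_k,
\end{equation}
with $z_j\in K\setminus\{0,1\}$ and $a_k,b_k\in\C^\times$. Let $z$ list all the $z_j$ that occur.

Clear denominators and apply Lemma \ref{definable} to the points $p_i$, $S(z_j)$ and $(a_k,b_k,0)$. We obtain a function $\ell_\lambda(p,z)$, definable over $\CB$ wherever the multiplicative relations behind \eqref{relation} hold. In $\CB$ it is given by
\[\ell_\lambda=\sum_i\lambda_iu_i-\sum_jn_jD(z_j).\]
Let $\ell$ be the tuple of these functions, and let $\zeta=(x,y,z,\ell(p,z))$, a tuple from $K$.
\medskip

\noindent{\bf Claim.} {\em The field type of $\zeta$ over $\C$ determines the type of $(p,z)$ over $\CB$.}

\begin{proof}[Proof of Claim]
Let $(p',z')$ give a tuple $\zeta'$ of the same field type. By Theorem \ref{categorical}, $\zeta$ and $\zeta'$ have the same type over $\CB$, so after an automorphism over $\CB$ we may assume that $\zeta=\zeta'$. The differences $d_i=p'_i-p_i$ then satisfy $\sum\lambda_id_i=0$ for all $\lambda\in L_0$. Hence there is a linear map $b$, vanishing on $W$, with $b(x_i\wedge y_i)=d_i$ for all $i$. The associated automorphism of Remark \ref{aut} fixes $K$ and $\CB$ pointwise and sends $p$ to $p'$.
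\end{proof}

By the Claim and compactness, there is a smooth Zariski open subset $Z$ of the locus of $\zeta$ over $\C$ such that $(x',y',z',\ell(p',z'))\in Z$ implies $p'\in X$.

In $\CB$, pull back $P^n$ to $Z$ along $(x,y)$. This gives an almost complex manifold with coordinates $(\zeta,u)\in Z\times\C^n$. On it, the $(0,1)$-part of the differential of $\sum\lambda_iu_i-\sum n_jD(z_j)$ is
\[\sum_i\lambda_i\vartheta(x_i,y_i)-\sum_jn_j\vartheta(z_j,1-z_j).\]
This vanishes by \eqref{relation}, because $\vartheta$ is additive in each argument, is antisymmetric, and vanishes on pairs of constants. So the equations which set these functions equal to the last coordinates of $\zeta$ are holomorphic. Their differentials are independent, since the vectors $\lambda$ are. They cut out an almost complex submanifold which is an affine bundle over $Z$, and is therefore connected. Its projection to $P^n$ is holomorphic, and the image is the set we were looking for.
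\end{proof}

\section{The main theorem}\label{sec-last}

\begin{proof}[Proof of Theorem \ref{main}]
The structure $\CB$ is definable in $\Rae$ by Lemma \ref{Ddef}. Let $\varphi$ be as in Definition \ref{phi}. Clause (1) is Theorem \ref{categorical}, clause (3) is Corollary \ref{quotient}, clause (4) is Theorem \ref{rigidity}, and clause (5) is Corollary \ref{real}. Clause (6) follows from Theorem \ref{J} and Proposition \ref{holomorphic}.

It remains to prove (2). An interpretation of an $L$-structure involves finitely many formulas. The existence of parameters for which these formulas interpret a model of $\varphi$ is a first order statement. So if a model of one of the complete theories $\mathrm{ACF}_0$, $\mathrm{RCF}$, $\Th(\Ran)$ or $\mathrm{CCM}$ interprets a model of $\varphi$, then so does its standard model. The complex field, the real field, and any finitely many compact complex manifolds with finitely many analytic subsets of their products, are definable in $\Ran$. This contradicts Theorem \ref{rigidity}.

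Finally, an infinite field interpretable in an algebraically closed field is isomorphic to it \cite[Theorem 4.15]{Po}. So no model of $\Th(\CB)$ is interpretable in an algebraically closed field of positive characteristic.
\end{proof}

\subsection{Concluding remarks}

The structures $\CB$ and $\CB_0$ have the same pure field, the same fibres and the same group of automorphisms over the field, and $\CB_0$ is algebraic. They are distinguished by a linear form on the Bloch group of $\Qb$. A classification of the uncountably categorical structures in o-minimal theories must therefore take regulators into account, in addition to strongly minimal sets and binding groups. We expect the higher Borel regulators to give further examples.

We leave three questions open. The first is whether Morley rank $3$ can be lowered to $2$. The second is whether Theorem \ref{rigidity} excludes every polynomially bounded structure; our proof uses the preparation theorem for $\Ran$. The third is whether a similar example can be an expansion of a connected group. The group law on $P$ given by its coordinates does not help, since together with \eqref{ops} it defines $D$. Thus a higher rank version of Theorem \ref{ehp} for groups remains possible.

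\end{document}
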